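\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\BB}{\mathbb{B}}
\newcommand{\di}{\partial}\newcommand{\ep}{\epsilon}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}
\newtheorem{Example}[Lemma]{Example}

\title[Infinite determinacy of degenerate vector fields]{Infinite determinacy of degenerate vector fields.\\ The Sternberg--Chen theorem without hyperbolicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $P$ be a quasi-homogeneous polynomial vector field on $\R^n$. We prove that formal conjugacy implies smooth conjugacy for all germs with principal part $P$ if and only if $P$ has no bounded trajectory besides the origin. This condition is also equivalent to the infinite determinacy of $P$ itself, to finite $C^k$-determinacy for every $k$, and to the inclusion of all flat fields in the tangent spaces to the orbits.

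For linear $P$ one recovers the theorem of Sternberg and Chen. There is no restriction on the dimension or the degree, and no genericity assumption. The condition remains sufficient when one adds a semisimple linear part commuting with $P$, and then it is needed only on the center subspace.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setup}
Let $M$ be the module of germs of smooth vector fields, over the ring $C^\infty(\R^n,0)$. Fix positive integer weights $w_1,\dots,w_n$ and put
\[
\delta_c(x)=(c^{w_1}x_1,\dots,c^{w_n}x_n),\qquad E=\sum w_ix_i\di_i,\qquad \bar w=\max w_i .
\]
Fix a function $\rho$, smooth and positive off the origin, with $\rho\circ\delta_c=c\rho$ for $c>0$.

The monomial field $x^\alpha\di_i$ has \emph{degree} $\langle w,\alpha\rangle-w_i$. Let $M_j\subset M$ consist of the germs whose Taylor series involve only degrees $\ge j$. Then $M_\infty=\bigcap M_j$ is the submodule of flat fields. A polynomial field $P$ is \emph{quasi-homogeneous of degree $d$} if $[E,P]=d\cdot P$. The germs in $P+M_{d+1}$ are said to have \emph{principal part} $P$.

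Let $G$ be the group of smooth diffeomorphism germs $h$ with $h_i=O(\rho^{w_i})$. It acts on $M$ by conjugacy and preserves the filtration. For equal weights it contains all the coordinate changes. Let $G_k$ be the analogous group of $C^k$-diffeomorphisms, and let $G^{(\infty)}\subset G$ consist of those $h$ for which $h-Id$ is flat. We study the following question.
\begin{equation}\label{Eq.Question}
\text{\em When does the orbit of a vector field $v$ contain $v+M_\infty$?}
\end{equation}

\subsection{Finite and infinite determinacy}
\begin{Definition}
A germ $v$ is \emph{infinitely determined} if $v+M_\infty\subseteq Gv$. It has the \emph{approximation property} if $v+M_\infty\subseteq G^{(\infty)}v$. It is \emph{finitely $C^k$-determined} if $v+M_j\subseteq G_kv$ for some $j<\infty$.
\end{Definition}
By Borel's lemma, the approximation property says that every formal conjugacy between $v$ and another smooth germ is the Taylor series of a smooth conjugacy.

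For a large class of filtered actions Belitskii and Kerner \cite{BK} reduce the inclusion $z+M_j\subseteq Gz$, with $j<\infty$, to the tangent space of the orbit. They first construct a formal equivalence, and then invoke an approximation theorem of Artin or Tougeron type. Conjugacy of vector fields is a differential equation, to which these theorems do not apply. Moreover, finite determinacy is rare for this action, already at the formal level \cite{Ic}. Thus \eqref{Eq.Question} is the main determinacy question here.

\subsection{}
For functions the answer is geometric: a quasi-homogeneous polynomial is infinitely determined exactly when it has no real critical point off the origin, see \cite{Wa}. For vector fields, Sternberg \cite{St} and Chen \cite{Ch} treat hyperbolic linear parts. We give the necessary and sufficient condition for an arbitrary principal part. The role of critical points is played by bounded trajectories.

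\subsection{Contents of the paper}
The results are stated in section \ref{Sec.Results}, and compared with earlier work in section \ref{Sec.History}.

In section \ref{Sec.Tangent} we solve the homological equation, assuming that there are no bounded trajectories. A stable/unstable splitting is not available, and a Lyapunov function is used in its place.

Section \ref{Sec.Obstruction} contains the converse, which is the harder direction. A bounded trajectory can be recurrent, and we cannot appeal to a $C^\infty$ closing lemma. We use instead that every field conjugate to $P$ inherits the symmetry $E$. Bounded trajectories are then excluded in four steps.

In section \ref{Sec.Final} we combine the two directions and add the semisimple linear parts.

\section{The main results and remarks}\label{Sec.Results}

\subsection{Conventions}
Throughout, $P$ is a quasi-homogeneous polynomial field of degree $d\ge0$. A \emph{bounded trajectory} is a maximal trajectory, other than the origin, whose image is bounded. Zeros off the origin, cycles and homoclinic loops are examples. The tangent space to the $G^{(\infty)}$-orbit of $v$ is $T_{(G^{(\infty)}v,v)}=[v,M_\infty]$.

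\subsection{The criterion}
\begin{Theorem}\label{Thm.Main}
The following conditions are equivalent.
\begin{enumerate}
\item[1.] $P$ has no bounded trajectory.
\item[2.] $M_\infty\subseteq T_{(G^{(\infty)}v,v)}$ for every $v\in P+M_{d+1}$.
\item[3.] Every $v\in P+M_{d+1}$ has the approximation property.
\item[4.] There is $N$ such that $v+M_{Nk}\subseteq G_kv$ for every $v\in P+M_{d+1}$ and every $k\ge1$.
\item[5.] $P$ is infinitely determined.
\item[6.] $P+M_\infty\subseteq G_kP$ for every finite $k$.
\end{enumerate}
\end{Theorem}
For linear $P$ condition 1 is hyperbolicity. In general it is equivalent to the existence of a quasi-homogeneous Lyapunov function (lemma \ref{Thm.Lyapunov}). In particular it is an open condition on the coefficients of $P$.

\subsection{Adding a semisimple linear part}
Let $S$ be a semisimple linear field commuting with $E$ and $P$. Let $X_0\subseteq\R^n$ be its center subspace, corresponding to the eigenvalues with zero real part. Then $P$ is tangent to $X_0$.
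\begin{Theorem}\label{Thm.Semisimple}
Suppose $d\ge1$ and $P|_{X_0}$ has no bounded trajectory. Then every $v\in S+P+M_{d+1}$ has the approximation property.
\end{Theorem}
No arithmetic or non-resonance condition on $S$ is required.

\begin{Example}
The following germs have the approximation property, in any dimension.
\begin{enumerate}
\item \emph{Generic nilpotent singularities.} Let $v$ have linear part $\sum_{i<n}x_{i+1}\di_i$, and suppose the coefficient $a$ of $x_1^2\di_n$ is non-zero. For the weights $w_i=n+i-1$ the principal part is $\sum_{i<n}x_{i+1}\di_i+ax_1^2\di_n$, of degree $1$. Along a bounded trajectory $x_n$ is monotone, so the limit sets are invariant subsets of $\{x_1=0\}$. They therefore equal $\{0\}$. This forces $x_n\equiv0$ and then $x\equiv0$. Hence there are no bounded trajectories.
\item \emph{Gradients.} Suppose the lowest homogeneous part $f_0$ of a function $f$ has degree $\ge2$ and no real critical point off the origin. Then $f_0$ is a Lyapunov function for the principal part of $\operatorname{grad}f$, in any Riemannian metric.
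\item \emph{Multiple Hopf singularities,} $\dot z_j=z_j\big(i\omega_j+\sum_la_{jl}|z_l|^2\big)+O(|z|^4)$, whenever the system $\dot r_j=r_j\sum_l\operatorname{Re}(a_{jl})r_l$ has no bounded trajectory in the orthant $r\ge0$.
\end{enumerate}
\end{Example}

\subsection{Diffeomorphisms}
\begin{Corollary}\label{Thm.Diffeo}
Suppose $d\ge1$ and $P$ has no bounded trajectory. Let $f$ be a smooth map germ with $f_i=x_i+P_i+O(\rho^{w_i+d+1})$. Then $f$ is the time-one map of a smooth vector field. Moreover, $f$ is $G^{(\infty)}$-conjugate to every germ with the same Taylor series.
\end{Corollary}

\subsection{The limits of the criterion}
If $P$ has a bounded trajectory, particular higher order terms can still make a germ infinitely determined. We do not characterize such germs, and we do not prove a converse to theorem \ref{Thm.Semisimple}. One might hope to apply condition 1 to the whole field $v$. This fails even for a polynomial sink.

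\begin{Example}
On $\R^3$, with coordinates $z=x_1+ix_2$ and $y$, consider the asymptotically stable system
\[
\dot z=(i-1)|z|^2z,\qquad \dot y=x_1y-y^3 .
\]
Add to $\dot y$ the flat term $F=\exp(-\log^2|z|)$, and suppose the two systems are smoothly conjugate. The linear part of the conjugacy preserves the field $x_1y\di_y$, hence its zero set and its divergence, hence the plane $y=0$. So the perturbed system has a smooth invariant surface $y=\eta(z)$. Comparing the lowest order terms in the invariance equation shows that $\eta$ is flat.

On this surface take the arc of trajectory with $-\pi\le\arg z\le0$ that passes through $z=-ir$ at $t=0$. Put $I(t)=\int_0^t(x_1-\eta^2)dt$. Then $I\ge c/r$ at both ends of the arc, for some $c>0$, while $|I|\le1$ for $|t|\le1$. Integrating $\frac{d}{dt}(\eta e^{-I})=Fe^{-I}$ gives $\exp(-2\log^2r)\le Ce^{-c/r}$. This is false for small $r$.
\end{Example}

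\subsection{Relation to earlier work}\label{Sec.History}
\begin{itemize}
\item For linear $P$ the implication $1\Rightarrow3$ is due to Sternberg \cite{St} and Chen \cite{Ch}. Takens \cite{Ta} treated degenerate germs on the line, and planar germs whose linear part is a rotation.
\item Belitskii gave sufficient conditions of contraction--expansion type for non-hyperbolic germs \cite{Be73}, \cite{Be78}. He also treated one zero eigenvalue, or one imaginary pair, together with hyperbolic directions \cite{Be86}.
\item In the plane, determinacy and embedding in flows were studied through desingularization by Dumortier, Rodrigues and Roussarie \cite{DRR}, \cite{DR}, where elliptic sectors appear as obstructions. Their results, and those of \cite{Be86}, include germs that are not controlled by one principal part.
\item Several tools used below are classical. For the homotopy method and the integration of flat terms along trajectories see \cite{Ro}. Lyapunov functions for homogeneous systems without bounded solutions go back to Krasovskii \cite{Kr}. The last step in the proof of theorem \ref{Thm.Semisimple} is the Belitskii--Samovol argument, see \cite{IL}.
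\end{itemize}
To our knowledge the sufficiency of condition 1 in arbitrary dimension is new, and so is its necessity.

\section{The tangent space in the absence of bounded trajectories}\label{Sec.Tangent}
In this section $L$ is a skew-symmetric linear field commuting with $E$ and $P$, and $\rho$ is chosen $L$-invariant. For theorem \ref{Thm.Main} one takes $L=0$.

\subsection{A Lyapunov function}
The field $\tilde P=\rho^{-d}P$ on $\R^n\setminus0$ commutes with the dilations. It is complete and has the same trajectories as $P$. Denote its flow by $x\mapsto x_\tau$.

\begin{Lemma}\label{Thm.Lyapunov}
$P$ has no bounded trajectory if and only if there are $q>0$ and a smooth function $V$ on $\R^n\setminus0$ with $V\circ\delta_c=c^qV$, $LV=0$ and $PV\ge\rho^{q+d}$.
\end{Lemma}
\begin{proof}
Given $V$, both limit sets of a bounded trajectory equal $\{0\}$. Then the strictly increasing function $V$ tends to zero at both ends, which is impossible.

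Conversely, compactness of $\{\rho=1\}$ gives $T,\ep>0$ such that, for every $x$, the set $\{|\tau|\le T:\rho(x_\tau)>2\rho(x)\}$ has measure at least $\ep$. Choose $q$ with $2^q\ep\ge3T$ and put
\[
V(x)=\int_0^T\Big(1-\frac\tau T\Big)\big(\rho(x_\tau)^q-\rho(x_{-\tau})^q\big)d\tau .
\]
Integration by parts gives $\tilde PV=-2\rho^q+\frac1T\int_{-T}^T\rho(x_\tau)^qd\tau\ge\rho^q$.
\end{proof}
For the rest of this section $P$ has no bounded trajectory.

\subsection{Global models}
We allow smooth dependence on a point $\theta$ of a torus $\Theta$ of any dimension, carrying a constant vector field $\omega$. For a function on $\Theta\times(\R^n\setminus0)$ put, pointwise,
\[
|f|_k=\max_{|\alpha|+|\alpha'|\le k}\rho^{\langle w,\alpha\rangle}|\di_x^\alpha\di_\theta^{\alpha'}f| .
\]
For a vector field we apply this to its components in the dilation-invariant frame $\{\rho^{w_i}\di_i\}$. If $u\in M_j$ then $|u|_k=O(\rho^j)$ for all $k$. Conversely, a $C^k$ field with $|u|_k=O(\rho^j)$ and $j\ge k\bar w$ extends to the origin as a $C^k$ field with zero $k$-jet.

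Fix a smooth positive function $\beta=\beta(\rho)$, equal to $\rho^d$ for $\rho\le1$ and to $\rho^{-d}$ for $\rho\ge2$. A \emph{model} is a field
\[
v=\omega+L+\beta\tilde P+r,\qquad |r|_1\le\ep_0\beta,\qquad |r|_k\le C_k\beta\ \text{ for all }k,
\]
where $r$ is tangent to $\R^n$. The constant $\ep_0$ is fixed so small that $vV\ge\frac12\beta\rho^q$. Every smooth family of germs in $\omega+L+P+M_{d+1}$ coincides near $x=0$ with a model. Indeed, multiply the higher order terms by a cut-off function of $\rho/c$, with $c$ small.

A model has a complete flow $\phi^t$. To an arc of a trajectory we assign the length $\tau=\int\beta\,|dt|$. Note that $|d\log\rho/d\tau|\le C$.

\begin{Lemma}\label{Thm.Escape}
1. There are $c,\lambda>0$ and a smooth dilation-invariant function $\chi$ on $\R^n\setminus0$, independent of the model, with the following property. If $y\in\operatorname{supp}\chi$ and $t\ge0$, or if $y\in\operatorname{supp}(1-\chi)$ and $t\le0$, then the arc from $y$ to $\phi^ty$ satisfies
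\[
\rho(\phi^ty)\ge ce^{\lambda\tau}\rho(y).
\]
2. If $d\ge1$, then for every $\ep>0$ all arcs satisfy $\tau\le\ep|t|+C_\ep$.
\end{Lemma}
\begin{proof}
1. We have $dV/d\tau\ge\frac12\rho^q$ and $|V|\le C\rho^q$. So during the first unit of $\tau$ the function $V$ increases by at least $2\kappa\rho(y)^q$, for a constant $\kappa>0$. If $V(y)\ge-\kappa\rho(y)^q$, then $V\ge\kappa\rho(y)^q$ at $\tau=1$. From then on $V$ grows exponentially, because $dV/d\tau\ge V/2C$. Together with $\rho^q\ge V/C$ this gives the bound for $t\ge0$. The case $V(y)\le\kappa\rho(y)^q$, $t\le0$, is symmetric. Take for $\chi$ a function of $V/\rho^q$ equal to $0$ below $-\kappa$ and to $1$ above $\kappa$.

2. On the compact set $\{\beta\ge\ep\}$ the function $V$ is bounded and $vV$ has a positive minimum. As $V$ is monotone, the total time spent in this set is uniformly bounded.
\end{proof}

\subsection{The homological equation}
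\begin{Proposition}\label{Thm.Homological}
Let $v$ be a model and $A=\mu\cdot Id+A_0+B$. Here $\mu\in\R$, with $\mu=0$ if $d=0$; $A_0$ is a constant skew-symmetric matrix; and $B$ is a matrix function with $|B|_k\le C_k\beta$ for all $k$. There is $N_0$ such that, whenever $k\ge1$, $j\ge N_0k$ and $|z|_k\le C\beta\rho^j$, the equation
\[
vu+Au=z
\]
has a $C^k$ solution with $|u|_k\le C'\rho^j$. The solution is given by a formula independent of $k$ and $j$. In particular, if $z$ is smooth, flat and compactly supported, then $u$ is smooth and flat. The constant $N_0$ depends only on $P$, $L$ and a bound for $|B|_0/\beta$.
\end{Proposition}
\begin{proof}
Let $U_t$ be the evolution operator of $\di_tz+vz+Az=0$. Thus $(U_tz)(x)=e^{-\mu t}\Phi_t(x)z(y)$, where $y=\phi^{-t}x$ and $\Phi_t$ is the fundamental matrix of $-(A_0+B)$ along the arc from $y$ to $x$. We claim that
\begin{equation}\label{Eq.Growth}
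|U_tz|_k(x)\le C_ke^{-\mu t+a(k+1)\tau}|z|_k(y),
\end{equation}
with $a$ independent of $k$.

Cut the arc into $m=O(1+\tau)$ pieces whose lengths are at most a small constant. On each piece apply a dilation to make $\rho$ close to $1$, and pass to the frames rotating with $\omega+L$ and $A_0$. These rotations lie in compact groups. The remaining coefficients are $O(\beta)$ in every $C^k$ norm, and they act during a time $O(1/\beta)$. Hence the transition map and the transition matrix of the piece are bounded in every $C^k$ norm. Let $K\ge2$ bound the first derivative of the map and the norm of the matrix. By the chain rule, the $k$-th derivatives of a composition of at most $m$ such maps are $O(K^{km})$. By the Leibniz rule, $|\Phi_t\cdot z\circ\phi^{-t}|_k(x)\le C_km^kK^{(k+1)m}|z|_k(y)$. This proves \eqref{Eq.Growth}.

For $\mu=0$ put
\begin{equation}\label{Eq.Solution}
u=\int_0^\infty U_t(\chi z)\,dt-\int_0^\infty U_{-t}\big((1-\chi)z\big)\,dt .
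\end{equation}
Suppose $\lambda j\ge a(k+1)+1$. By \eqref{Eq.Growth} and lemma \ref{Thm.Escape}, the norm $|\cdot|_k$ of each integrand at $x$ is at most
\[
C\rho(x)^je^{-\tau}\beta(y)=C\rho(x)^je^{-\tau}\,d\tau/dt .
\]
Since $\beta(y)\ge ce^{-C\tau}\beta(x)$, we have $\tau\to\infty$ as $t\to\infty$, locally uniformly in $x$. So the integrals converge locally in $C^k$, and $|u|_k\le C'\rho^j$. The equation follows from $(v+A)U_t=-\di_tU_t$.

For $\mu>0$ put $u=\int_0^\infty U_tz\,dt$, and for $\mu<0$ put $u=-\int_0^\infty U_{-t}z\,dt$. Convergence and the estimate follow from \eqref{Eq.Growth}, the bound $\rho(y)\le e^{C\tau}\rho(x)$, and part 2 of lemma \ref{Thm.Escape}.
\end{proof}

\begin{Corollary}\label{Thm.Homotopy}
Let $v\in\omega+P+M_{d+1}$ and $Z$ be smooth families of germs over $\Theta$. There is $N$, depending only on $P$, such that:
\\1. If $Z\in M_{Nk}$, then $h^*(v+Z)=v$ for a $C^k$ family $h$ of elements of $G_k$.
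\\2. If $Z\in M_\infty$, then $Z=[v,u]$ for a smooth flat $u$, and $h^*(v+Z)=v$ for a smooth family $h$ of elements of $G^{(\infty)}$.
\end{Corollary}
\begin{proof}
In the frame $\{\rho^{w_i}\di_i\}$ the operator $u\mapsto[v,u]$ of a model has the form $v+B$, with $|B|_k\le C_k\beta$. The bound on $|B|_0/\beta$ depends only on $P$. So proposition \ref{Thm.Homological} applies to it.

Add to $\Theta$ a circle with coordinate $s$, put $v_s=v+\sin^2(\pi s)Z$, and solve $[v_s,u_s]=\di_sv_s$ near $x=0$. The flow $h_s$ of the non-autonomous field $u_s$ satisfies $\di_s(h_s^*v_s)=h_s^*(\di_sv_s+[u_s,v_s])=0$. Take $h=h_{1/2}$. The bound $|u_s|_k=O(\rho^{Nk-d})$ gives $h\in G_k$ when $N$ is large enough. If $Z$ is flat, then so are $u_s$ and $h-Id$.
\end{proof}

\section{Bounded trajectories obstruct the determinacy}\label{Sec.Obstruction}
In this section we assume condition 6 of theorem \ref{Thm.Main} and prove that $P$ has no bounded trajectory. Put $\BB=\{\rho\le1\}$. By a dilation we always place the closure of a bounded trajectory in the interior of $\BB$.

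\subsection{Conjugacies on a fixed ball}
\begin{Lemma}\label{Thm.Uniform}
Let $Z$ be a smooth field with compact support in $\R^n\setminus0$, and let $\eta>0$. For all sufficiently small $\ep$ there is a $C^4$ embedding $g:\BB\to\R^n$ with
\[
g(0)=0,\qquad g^*P=P+\ep Z,\qquad |g^*E-E|_3\le\eta\rho .
\]
In particular the field $Y=g^*E-E$ satisfies, on $\BB\setminus0$,
\begin{equation}\label{Eq.Euler}
[P,Y]=\ep\big([E+Y,Z]-d\cdot Z\big).
\end{equation}
\end{Lemma}
\begin{proof}
Fix $k=\bar w+4$. Call $h\in G_k$ \emph{unipotent} if $h_i-x_i=O(\rho^{w_i+1})$. This is a closed condition on the $\bar w$-jet. By Taylor's formula, a unipotent $h$ satisfies
\begin{equation}\label{Eq.Rescale}
\delta_c^{-1}h\delta_c=Id+O(c)\quad\text{in }C^k(\{\rho\le3\}),\qquad c\to0,
\end{equation}
uniformly when $h$ is bounded in $C^k$ on a fixed ball. For any $h\in G_k$ the limit $h^0=\lim\delta_c^{-1}h\delta_c$ is a quasi-homogeneous polynomial automorphism. If $h^*P-P$ is flat, then $h^0$ preserves $P$, and we may replace $h$ by $(h^0)^{-1}h$. So all the conjugacies in condition 6 can be taken unipotent.

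Consider the Fr\'echet space of smooth fields on $\R^n$ that are flat at $0$. Let $\mathcal A_j$ be the set of those $W$ for which $f^*P=P+W$ on $\{|x|\le1/j\}$, for some unipotent $f$ with $\|f\|_{C^{k,1}}\le j$ and $|f(x)-f(y)|\ge|x-y|/j$. These sets are closed, by Arzel\`a--Ascoli, and they cover the space. By Baire's theorem some $\mathcal A_j$ contains a neighborhood of a field $W_0$. This neighborhood is defined by a $C^K$ seminorm, with $K\ge k$. By smoothing and Arzel\`a--Ascoli, such an $f$ exists also for $W=W_0+W'$, where $W'$ is only of class $C^K$, is small in this seminorm, and has compact support off the origin.

Choose a unipotent $h\in G_{K+1}$ with $h_*P=P+W_0$. We may cut $Z$ off outside $\{\rho\le2\}$. For a small $c$, and then a small $\ep$, take the map $f$ corresponding to $W'=\ep c^d(h\delta_c)_*Z$. Put $g=\delta_c^{-1}fh\delta_c$. As $\delta_c^*P=c^dP$, we get $g^*P=P+\ep Z$ on $\BB$. The maps $fh$ are unipotent and bounded in $C^k$, uniformly in $c$ and $\ep$. So \eqref{Eq.Rescale} gives $|g^*E-E|_3\le Cc\rho$, and we choose $c\le\eta/C$.

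Finally, \eqref{Eq.Euler} is the pull-back of the identity $[E,P]=d\cdot P$.
\end{proof}

In the coordinates $\sigma=\log\rho$ and $\vartheta\in\{\rho=1\}$ we have
\begin{equation}\label{Eq.Skew}
E=\di_\sigma,\qquad \tilde P=a(\vartheta)\di_\sigma+b(\vartheta),
\end{equation}
where $b$ is a vector field on $\{\rho=1\}$. Adding a multiple of $E$ does not change the motion of $\vartheta$.

\subsection{Compact invariant sets}
\begin{Lemma}\label{Thm.Step1}
$P$ has no non-empty compact invariant set in $\R^n\setminus0$.
\end{Lemma}
\begin{proof}
Suppose it has. Among the ergodic probability measures of $\tilde P$ with compact support in $\R^n\setminus0$ choose one, $\nu$, with the least number of zero Lyapunov exponents, counted with multiplicity. This number is preserved by $C^1$ conjugacies and by positive $C^1$ changes of time, applied to the field and the measure. By \eqref{Eq.Skew}, the exponents of $\nu$ are those of $b$ for the projected measure, together with the exponent $0$ of the invariant direction $\di_\sigma$.

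After a dilation, the support of $\nu$ lies in $\{|\sigma-\sigma_0|\le\ell\}$, where $\ell>0$ and $\sigma_0+3\ell<0$. Take $Z=-\psi(\sigma)\rho^dE$, where $\psi$ has compact support and equals $\sigma-\sigma_0$ for $|\sigma-\sigma_0|\le3\ell$. For $\ep>0$ and $x\in\operatorname{supp}\nu$ put
\[
u(x)=-\ep\int_{-\infty}^0e^{\ep\tau}\big(\sigma(x_\tau)-\sigma_0\big)d\tau .
\]
Then $|u|\le\ell$, and $\dot u=-\ep(\sigma+u-\sigma_0)$ along $\tilde P$. So the continuous map $(\sigma,\vartheta)\mapsto(\sigma+u,\vartheta)$ sends $\nu$ to an ergodic measure of $\rho^{-d}(P+\ep Z)$, with compact support in $\BB\setminus0$. Its projection is the same, but the exponent of $\di_\sigma$ is now $-\ep$. By lemma \ref{Thm.Uniform} this measure can be transferred to $\tilde P$, which contradicts the choice of $\nu$.
\end{proof}
Thus $P$ does not vanish off the origin, and both limit sets of any bounded trajectory contain the origin. This settles the case $n=1$. From now on $m=n-1\ge1$.

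\subsection{Non-recurrent trajectories}
Let $J^2$ be the space of $2$-jets at $0$ of vector fields on $\R^m$, not necessarily vanishing at $0$. To a sequence $H=(H_j)$ of diffeomorphism germs of $(\R^m,0)$ associate the vector space $\Lambda(H)=\{\xi\in J^2:\ (H_j)_*\xi\to0\}$.

\begin{Lemma}\label{Thm.Jets}
$\Lambda(H^+)+\Lambda(H^-)\ne J^2$ for any two sequences $H^\pm$.
\end{Lemma}
\begin{proof}
Let $H$ be either sequence. Let $\Lambda_i$, $i=0,1,2$, be the space of degree $i$ terms of those elements of $\Lambda(H)$ that have no terms of lower degree. The matrices $A$ with $DH_j(0)\,A\,DH_j(0)^{-1}\to0$ are nilpotent, and they form a Lie algebra $\mathfrak a\supseteq\Lambda_1$. By Engel's theorem $\mathfrak a$ is strictly triangular in suitable linear coordinates. Hence
\[
\dim\Lambda_0+\dim\Lambda_1\le m+\tbinom m2=\tfrac12(m+m^2).
\]
This is half the dimension of the space of $1$-jets. So, if the sum equals $J^2$, then $\Lambda_0=\R^m$ for both sequences.

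Let $Q\in\Lambda_2$ and $\xi\in\Lambda(H)$. The $1$-jet of $[\xi,Q]$ is the linear field $\di_{\xi(0)}Q$. Its transforms by $H_j$ tend to zero, so it lies in $\mathfrak a$. As $\xi(0)$ is arbitrary, the component $Q_i$ depends only on $y_{i+1},\dots,y_m$. Therefore $\dim\Lambda_2\le\binom{m+1}3<\frac m2\binom{m+1}2$. This gives $\dim\Lambda(H)<\frac12\dim J^2$ for both sequences, a contradiction.
\end{proof}

\begin{Lemma}\label{Thm.Step2}
Every point of a bounded trajectory $\gamma$ belongs to the $\alpha$- or the $\omega$-limit set of $\gamma$.
\end{Lemma}
\begin{proof}
Otherwise some point of $\gamma$ has a flow box in $\BB$, with coordinates $(t,y)$ and $P=\di_t$, that meets $\gamma$ only along $y=0$. Write $X^\perp$ for the $y$-component of a field $X$. From $[E,P]=d\cdot P$ we get $E=e_0(t,y)\di_t+e(y)$, with $\di_te_0=-d$. Here $e(0)\ne0$: otherwise $b$ vanishes at this point, and $\gamma$ is an unbounded orbit of $E$.

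Let $Z=\kappa(t)\zeta(y)$ be supported inside the box, where $\zeta$ is a field on $\R^m$ and $\int\kappa\,dt=1$. Integration by parts gives
\[
\int\big([E,Z]-d\cdot Z\big)^\perp dt=[e,\zeta].
\]
As $e(0)\neq0$, the right hand side can have any $2$-jet at $0$. Choose fields $Z_i$ for which these jets form a basis of $J^2$. Lemma \ref{Thm.Uniform} provides the corresponding fields $Y_i$. Let $Y_i^+$ and $Y_i^-$ be the restrictions of $Y_i^\perp$ to the exit and the entrance of the box. By \eqref{Eq.Euler},
\[
Y_i^+-Y_i^-=\ep\big([e,\zeta_i]+O(\eta)\big)\quad\text{in }C^2 .
\]
So for small $\eta$ the $2$-jets of $Y_i^+-Y_i^-$ span $J^2$.

Choose points $p_j\to0$ on the forward half of $\gamma$, and put $c_j=\rho(p_j)$. We may assume that the points $\delta_{c_j}^{-1}p_j$ converge, and we fix a flow box around their limit. Following the trajectories of $P$ to $p_j$, and then applying $\delta_{c_j}^{-1}$, defines a germ of diffeomorphism between the transversals of the two boxes. After a translation it becomes a germ $H_j^+$ of $(\R^m,0)$, independent of $i$.

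Near the forward half of $\gamma$ we have $Z_i=0$, so $[P,Y_i]=0$ there. Hence $(H_j^+)_*Y_i^+$ is the transversal component of $\delta_{c_j}^*Y_i$. Its $2$-jet is $O(c_j)$, because $|Y_i|_3\le\eta\rho$. Thus the $2$-jet of $Y_i^+$ lies in $\Lambda(H^+)$. The backward half gives a sequence $H^-$ in the same way. This contradicts lemma \ref{Thm.Jets}.
\end{proof}

\subsection{The height of a recurrent trajectory}
The \emph{height} of a bounded trajectory is the supremum of $\rho$ on it. Put $\rho^\pm=\limsup_{\tau\to\pm\infty}\rho(x_\tau)$. By lemma \ref{Thm.Step2} the height equals $\max(\rho^+,\rho^-)$.

\begin{Lemma}\label{Thm.Step3}
Let $\gamma$ be a bounded trajectory. Then $\rho^+=\rho^-$. For every $0<\ell<\rho^+$ the closure of $\gamma$ contains a trajectory of height $\ell$.
\end{Lemma}
\begin{proof}
Suppose $\rho^+<\ell_1<\ell_2<\rho^-$; the opposite case follows by reversing time. Take $Z=\psi(\rho)\rho^dE$, where $\psi$ has compact support, vanishes on $[0,\ell_1]$ and is positive on $(\ell_1,1]$. For $\ep>0$ consider the trajectory of $\rho^{-d}(P+\ep Z)$ that coincides with $\gamma$ for large $\tau$. By \eqref{Eq.Skew}, its radius satisfies
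\[
\rho_\ep(\tau)=\rho(x_\tau)\exp\Big(-\ep\int_\tau^\infty\psi(\rho_\ep)\Big).
\]
So it stays in $\BB$. The integral $\int_\R\psi(\rho_\ep)$ is finite, since otherwise $\rho_\ep\to0$ as $\tau\to-\infty$, and the integrand would have compact support. As $\log\rho_\ep$ is Lipschitz, both limit sets of this trajectory lie in $\{\rho\le\ell_1\}$. But for small $\ep$ it reaches $\{\rho>\ell_2\}$, by continuous dependence on a finite time interval. Its image under the conjugacy of lemma \ref{Thm.Uniform} contradicts lemma \ref{Thm.Step2}.

For the second statement, recall that $\liminf_{\tau\to+\infty}\rho(x_\tau)=0$. So there are arcs of $\gamma$ inside $\{\rho\le\ell\}$ that start on $\{\rho=\ell\}$ and end arbitrarily close to the origin. Their durations tend to infinity. Take a limit of their initial points. It lies on $\{\rho=\ell\}$, its trajectory lies in $\bar\gamma$, and its forward half lies in $\{\rho\le\ell\}$. By the first statement this trajectory has height $\ell$.
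\end{proof}

\subsection{Changes of time}
\begin{Proposition}\label{Thm.Necessity}
$P$ has no bounded trajectory.
\end{Proposition}
\begin{proof}
Otherwise lemma \ref{Thm.Step3} gives trajectories $\gamma_1,\dots,\gamma_n\subset\bar\gamma_1$ of heights $1>\ell_1>\dots>\ell_n$. Fix $0<\ell_{n+1}<\ell_n$. Choose compactly supported functions $\psi_i$ vanishing on $[0,\ell_{i+1}]$, with $\psi_i'>0$ on $(\ell_{i+1},1]$. Apply lemma \ref{Thm.Uniform} to $Z=\psi_i(\rho)P$, with $\ep>0$ and $\eta$ small. Equation \eqref{Eq.Euler} becomes
\[
[P,Y_i]=f_iP,\qquad f_i=\frac{\ep\psi_i'(\rho)\cdot(E+Y_i)(\rho)}{1+\ep\psi_i(\rho)} .
\]
On $\BB\setminus0$ the function $f_i$ is positive for $\rho>\ell_{i+1}$ and vanishes elsewhere.

Some non-trivial combination $Y=\sum_{i=1}^n c_iY_i$ is proportional to $P$ at a chosen point of $\gamma_1$. Since $[P,Y]$ is a multiple of $P$, this proportionality persists along $\gamma_1$, and hence on $\bar\gamma_1\setminus0$. On this set $Y=uP$ with $u$ continuous, and $\dot u=\sum c_if_i$ along the trajectories of $P$.

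Let $i$ be the largest index with $c_i\ne0$. On $\gamma_i$ the functions $f_1,\dots,f_{i-1}$ vanish, so $\dot u=c_if_i$. By lemma \ref{Thm.Step3}, $\gamma_i$ returns at arbitrarily large times to the compact set $\bar\gamma_1\cap\{2\rho\ge\ell_i+\ell_{i+1}\}$. On this set $u$ is bounded, while $f_i$ is bounded away from zero near it. Hence $\int^{+\infty}f_i\,dt=\infty$ along $\gamma_i$, which contradicts the boundedness of $u$ at the return times.
\end{proof}

\section{The determinacy results}\label{Sec.Final}

\subsection{Proof of theorem \ref{Thm.Main}}
Condition 1 implies 2, 3 and 4 by corollary \ref{Thm.Homotopy}. The implications $3\Rightarrow5\Rightarrow6$ and $4\Rightarrow6$ are immediate, and $6\Rightarrow1$ is proposition \ref{Thm.Necessity}.

It remains to prove $2\Rightarrow5$. Let $v=P+Z$ with $Z$ flat. By condition 2 there is a flat $Y$ with $[v,Y]=[E,Z]-d\cdot Z$, that is, $[E+Y,v]=d\cdot v$. The field $E$ has no bounded trajectory, so $h^*(E+Y)=E$ for some $h\in G^{(\infty)}$. Then $h^*v-P$ is both flat and quasi-homogeneous. Hence it is zero.\qed

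\subsection{Proof of corollary \ref{Thm.Diffeo}}
On formal series the operator $f^*-Id$ raises the weighted order by at least $d$. So $\log f^*$ is a formal vector field with principal part $P$. Realize it by a smooth field $v$, with flow $\phi^t$. Then $g=\phi^{-1}\circ f$ lies in $G^{(\infty)}$.

Let $\kappa(\theta)$ equal $0$ near $\theta=0$ and $1$ near $\theta=1$. The isotopy $\phi^\theta\circ\big(Id+\kappa(\theta)(g-Id)\big)$ joins $Id$ to $f$. It is generated by $v+Z_\theta$, where $Z_\theta$ is flat and vanishes for $\theta$ near $0$ and $1$. By corollary \ref{Thm.Homotopy}, with $\Theta=\R/\Z$ and $\omega=\di_\theta$, the fields $\di_\theta+v+Z_\theta$ and $\di_\theta+v$ are conjugate. So their return maps $f$ and $\phi^1$ are $G^{(\infty)}$-conjugate. The same $v$ serves for all germs with the Taylor series of $f$.\qed

\subsection{Smooth center manifolds}
We use the following facts from \cite[Theorem 4.1]{HPS}. A compact invariant $C^1$ manifold of a smooth flow that is (eventually) $r$-normally hyperbolic is of class $C^r$. Under a $C^r$-small perturbation it persists as a $C^r$-close, $r$-normally hyperbolic manifold, which contains all the trajectories staying near it. We also use that a continuous linear cocycle over a flow on a compact metric space grows uniformly subexponentially if all its Lyapunov exponents vanish for all ergodic measures \cite{Sc}.

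\begin{Lemma}\label{Thm.Center}
Let $P$ and $L$ be as in section \ref{Sec.Tangent}, with $d\ge1$ and no bounded trajectory. Consider a system $\dot x=f(s,x,y)$, $\dot y=g(s,x,y)$, smooth in all variables, with parameter $s\in\R/\Z$. Suppose that $f(s,\cdot,0)\in L+P+M_{d+1}$, that $g(s,\cdot,0)$ is flat, and that $\di_yg(s,0,0)=A$ is a constant hyperbolic matrix. Then near $x=0$ there is a smooth invariant graph $y=\eta(s,x)$, flat at $x=0$.
\end{Lemma}
\begin{proof}
Put $N=\bar w+d+1$ and substitute $(\delta_cx,c^Ny)$ for $(x,y)$. For $\rho\le3$ and $|y|\le1$ the system becomes
\[
\dot x=Lx+c^d\big(P+c\,r_c(s,x)+c\,b_c(s,x,y)y\big),\qquad \dot y=Ay+c\,g_c(s,x,y).
\]
Here $r_c\in M_{d+1}$, and $r_c$, $b_c$, $g_c$ are bounded in every $C^k$ as $c\to0$. Multiply all the terms other than $Lx$ and $Ay$ by a smooth function $\kappa(\rho)$, equal to $1$ for $\rho\le1$, positive for $\rho<2$, and zero for $\rho\ge2$. Compactify the $x$-space to a sphere and add the equation $\dot s=0$.

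For $c=0$ the compact manifold $y=0$ is $r$-normally hyperbolic for every $r$. So for small $c$ there is an invariant graph $y=\eta(s,x)$, bounded in $C^N$ uniformly in $c$. At $x=0$ it is a center manifold. The $N$-jet of a center manifold is uniquely determined, and here it is zero. Thus $|\eta|\le C\rho^N$. Consequently, for small $c$, the function $V$ of lemma \ref{Thm.Lyapunov} satisfies $\dot V\ge\frac12c^d\kappa\rho^{q+d}$ on the graph.

Every invariant probability measure on the graph is therefore carried by $\{x=0\}\cup\{\rho\ge2\}$. At $x=0$ the tangential linear part has the eigenvalues of $L$, and on $\{\rho\ge2\}$ the tangential flow is a rotation. So all the tangential exponents vanish, and the tangential derivative grows subexponentially in both directions of time. Hence, for this fixed $c$, the graph is $r$-normally hyperbolic for every $r$. It is thus smooth, and it is flat at $x=0$ by the uniqueness of jets.
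\end{proof}

\subsection{Proof of theorem \ref{Thm.Semisimple}}
Choose linear quasi-homogeneous coordinates $(x,y)$ in which $X_0=\{y=0\}$ and $S=S'+L$. Here $S'=\sum\lambda_iy_i\di_{y_i}$ with real $\lambda_i\ne0$, and $L$ is skew-symmetric and commutes with $S'$. The operator $\operatorname{ad}S$ is semisimple in each degree. So, after a Poincar\'e--Dulac change of coordinates in the degrees $>d$, the Taylor series of $v$ commutes with $S$, and hence with $S'$.

Let $Z$ be flat and $v_s=v+\sin^2(\pi s)Z$. We may conjugate this family by any smooth family of elements of $G^{(\infty)}$. As in corollary \ref{Thm.Homotopy}, it then suffices to solve $[v_s,u]=\di_sv_s$ with $u$ smooth and flat at the origin. If $X_0=0$, only Step 3 is needed.

\emph{Step 1. Straightening.} The Taylor series of $v_s$ is tangent to $X_0$. By lemma \ref{Thm.Center} we can make $v_s$ itself tangent to $X_0$. Let $\dot y=A(s,x)y$ be its normal linearization. Modulo flat terms, $A$ preserves the eigenspaces of $S'$.

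Split $y=(y',y'')$ into one eigenspace and the sum of the others. The graphs $y''=Wy'$ evolve by the Riccati equation
\[
\dot W=A_{21}+A_{22}W-WA_{11}-WA_{12}W .
\]
Here $A_{21}$ is flat, and the linear part in $W$ is hyperbolic at the origin. Lemma \ref{Thm.Center} gives a flat invariant section $W(s,x)$. Doing this for every eigenspace, we can assume that $A(s,x)$ commutes with $S'$.

\emph{Step 2. Jets along $X_0$.} Expand the equation in powers of $y$. Let $a_i$ denote the coefficients of the fields $y^\alpha\di_x$ in $u$ with $|\alpha|=i$, and $b_i$ those of $y^\alpha\di_y$. In the order $b_0,a_0,b_1,a_1,\dots$ the system is triangular. Its diagonal blocks involve only $v_s|_{X_0}$ and $A$.

Use the frames $\rho^{w_l-\langle w,\alpha\rangle}y^\alpha\di_l$, where $\rho=\rho(x)$ and $\di_l$ is a coordinate field. Split each block into the eigenspaces of $\operatorname{ad}S'$. Near $x=0$ each piece has the form $v_s|_{X_0}+\mu\cdot Id+A_0+B$. Here $\mu$ is an eigenvalue of $\operatorname{ad}S'$. The matrix $A_0$ is induced by $L$, so it is skew-symmetric in a suitable basis. Finally $|B|_k=O(\rho^d)$, because $v_s-S\in M_d$.

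Fix one model for $v_s|_{X_0}$, and one cut-off function for all the matrices $B$ and all the right hand sides. Proposition \ref{Thm.Homological} then solves the equations successively, on a neighborhood of $0\in X_0$ independent of $i$. All the coefficients are smooth and flat at $x=0$. By Borel's lemma they are the $y$-Taylor coefficients of a smooth field $u_1$, flat at the origin. The remainder $Z'=\di_sv_s-[v_s,u_1]$ is flat along $X_0$.

\emph{Step 3. The remainder.} Cut off $Z'$ and the non-linear terms of $v_s$ in a small ball. The $y$-component of $v_s$ becomes $A(0)y+O(\ep|y|)$, with $\ep$ small. As $A(0)$ is hyperbolic, there is a quadratic form $V(y)$ with $v_sV\ge\frac12|y|^2$. The proof of part 1 of lemma \ref{Thm.Escape} now applies with $|y|$ in place of $\rho$ and $\tau=|t|$. It gives a function $\chi(y/|y|)$.

The fields $\chi Z'$ and $(1-\chi)Z'$ are smooth, compactly supported and flat along $X_0$. Every derivative of the flow $\phi^t$ grows at most exponentially in $|t|$. So formula \eqref{Eq.Solution}, with $U_t=\phi^t_*$ and $z=Z'$, converges with all its derivatives to a field $u_2$ that is flat along $X_0$. It satisfies $[v_s,u_2]=Z'$. Take $u=u_1+u_2$.\qed

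\end{document}
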